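\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\hecke}{{\mathcal H}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quadratic and cubic fields of prime discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

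\begin{abstract}
We prove that every odd integer $m\ge 1$ is the order of an ideal class of
$\Q(\sqrt{-p})$ for infinitely many primes $p\equiv 3\pmod 4$, and that
infinitely many cubic fields of each signature have prime discriminant.
The primes are detected by the parity of the class numbers in the trace formula
for a definite quaternion algebra.
\end{abstract}

\maketitle

\section{Introduction}

Nagell \cite{nagell} and Ankeny and Chowla \cite{ankeny} showed that any given
integer divides the class numbers of infinitely many imaginary quadratic fields.
Their discriminants come from the values of polynomials such as $x^2-4w^m$, which
are too sparse for the known methods of finding primes. The circle method does
give discriminants with two prime factors: Byeon and Lee \cite{byeon} found
infinitely many such fields with an ideal class of any prescribed even order.
For $\Q(\sqrt{-p})$ with $p\equiv 1\pmod 4$ there are results on divisibility by
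powers of two, see \cite{milovic}. But when the discriminant is $-p$ the class
number is odd, and to our knowledge no integer $m>1$ was known to divide it for
infinitely many primes $p$.

By class field theory, the case $m=3$ asks for infinitely many complex cubic
fields of prime discriminant. Here sieve methods apply. Belabas and Fouvry
\cite{belabas} obtained cubic fields whose discriminants are squarefree with at
most seven prime factors, and Taniguchi and Thorne \cite{taniguchi} lowered
seven to three. In this paper we reach prime discriminants in both problems.

\begin{thm}\label{thm:imag}
Let $m\ge 1$ be odd. There are infinitely many primes $p\equiv 3\pmod 4$ such
that the class group of $\Q(\sqrt{-p})$ has an element of order $m$. One may also
prescribe, for each of finitely many primes, whether it is split or inert in
$\Q(\sqrt{-p})$.
\end{thm}

\begin{thm}\label{thm:cubic}
Infinitely many primes $p$ are discriminants of totally real cubic fields, and
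for these $p$ the class number of $\Q(\sqrt p)$ is divisible by $3$. Likewise,
for infinitely many primes $p$ there is a complex cubic field of discriminant
$-p$.
\end{thm}

\begin{cor}\label{cor:apps}
Let $m\ge 3$ be odd. Each of the following holds for infinitely many primes $p$.
\begin{itemize}
\item[(i)] The class number $h_p^+$ of $\Q(\zeta_p+\zeta_p^{-1})$ is divisible by $3$.
\item[(ii)] The class number of $\Q(\zeta_p)$ is divisible by $m$.
\item[(iii)] The dihedral group of order $2m$ is the Galois group of an extension
of $\Q$ in which $p$ is the only ramified finite prime.
\end{itemize}
\end{cor}

Ankeny, Chowla and Hasse \cite{ach} proved that $h_p^+>1$ for certain primes of
the form $n^2+1$. We know of no earlier unconditional proof that $h_p^+>1$, or
that $\Q(\sqrt p)$ has class number greater than one, for infinitely many $p$.
The realization of dihedral groups with one ramified finite prime was obtained by
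Plans \cite{plans} under Schinzel's Hypothesis H.

The proof uses no sieve. An imaginary quadratic field with odd class number has
only one ramified prime, so it is enough to show that a suitable weighted sum of
class numbers of the fields $\Q(\sqrt{x^2-4w^{2m}})$ is odd. We arrange for this
sum to be the trace of a Hecke operator whose eigenvalues are traces of $m$-th
powers of Frobenius elements. When the mod $2$ Galois representations involved
have large image, such operators generate the whole $2$-adic Hecke algebra. It
then suffices to exhibit any one Hecke operator with odd trace, and this can be
done directly. The facts about class groups and cubic fields that we need are in
\S\ref{sec:class}, and the trace formula argument is in \S\ref{sec:trace}.

Finding a class number prime to $\ell$ by showing that a sum of class numbers is
prime to $\ell$ is an idea of Hartung \cite{hartung}. Horie \cite{horie} and
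Wiles \cite{wiles} developed it using trace formulas and Galois representations;
see also \cite{hoang}. Those works concern indivisibility by odd primes $\ell$.
We take $\ell=2$, and confine the sum to fields which contain a class of order
$m$. To force large image we use the good-dihedral primes of Khare and
Wintenberger \cite{kw}.

\begin{remark}
Our results for real quadratic fields rest on reflection, and so are limited to
divisibility by $3$. We do not know how to prove Theorem \ref{thm:imag} with
$\Q(\sqrt p)$ in place of $\Q(\sqrt{-p})$ for odd $m>3$.
\end{remark}

\section{Ideal classes from elements of norm one}\label{sec:class}

Write $h(K)$ for the class number of $K$. For a rational number $t$ with $|t|<2$,
let $\beta_t$ be a root of $X^2-tX+1$ and put
$$
K_t\ =\ \Q(\beta_t)\ =\ \Q(\sqrt{t^2-4}).
$$
This is an imaginary quadratic field, and $\beta_t$ has norm one. Let $v$ be a
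prime. If $t\in\Z_v$, then $\beta_t$ is a unit at the primes above $v$. If
$\ord_v t=-a<0$, the Newton polygon shows that $v$ splits in $K_t$ and that
$\beta_t$ has valuations $a$ and $-a$ at the two primes above it.

The first lemma is a form of the classical construction of \cite{nagell,ankeny}.

\begin{lem}\label{lem:order}
Let $m\ge 3$ be odd. Suppose that the denominator of $t$ is an $m$-th power and
that $K_t\ne\Q(i),\Q(\sqrt{-3})$. Suppose also that there are a prime
$s_0\equiv 1\pmod m$ and a primitive root $g$ modulo $s_0$ such that
$t\in\Z_{s_0}$ and $t\equiv g+g^{-1}\pmod{s_0}$. Then $(\beta_t)=\mathfrak b^m$
for a fractional ideal $\mathfrak b$ whose class has order $m$. Moreover $\beta_t$
is not an $\ell$-th power in $K_t$ for any prime $\ell\mid m$.
\end{lem}

\begin{proof}
All valuations of $\beta_t$ are multiples of $m$, which gives $\mathfrak b$. As
$s_0\ge 7$, the roots $g^{\pm1}$ of $X^2-tX+1$ modulo $s_0$ are distinct. So $s_0$
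splits in $K_t$, and $\beta_t\equiv g$ modulo one of the primes above it. If
$\ell\mid m$, then $g$ is not an $\ell$-th power in $\F_{s_0}$, hence $\beta_t$ is
not an $\ell$-th power in $K_t$. Finally, if $\mathfrak b^{m/\ell}=(\delta)$, then
$\beta_t=\pm\delta^\ell=(\pm\delta)^\ell$, which has just been excluded.
\end{proof}

Next is the case of Scholz's reflection \cite{scholz} that we need. We use the
following formula of Hasse \cite{hasse}. If a non-Galois cubic field has normal
closure $N$, and the quadratic subfield $k$ of $N$ has discriminant $d$, then the
cubic field has discriminant $df^2$, where $f$ is the conductor of $N/k$.

\begin{lem}\label{lem:reflect}
Let $t$ satisfy the hypotheses of Lemma \ref{lem:order} with $m=3$. Suppose that
$t\in 2+3^6\Z_3$ and that $K_t=\Q(\sqrt{-3p})$ for a prime $p\equiv 1\pmod 4$.
Then $Y^3-3Y-t$ defines a totally real cubic field of discriminant $p$, and
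$3\mid h(\Q(\sqrt p))$.
\end{lem}

\begin{proof}
Put $\beta=\beta_t$ and $M=K_t(\sqrt{-3})=\Q(\sqrt p,\sqrt{-3})$, and let
$\delta^3=\beta$. Since $\beta$ is not a cube in $K_t$, the extension
$M(\delta)/M$ is cyclic of degree $3$. It is unramified at the primes not above
$3$, because $(\beta)$ is the cube of an ideal. From $(\beta-1)^2=(t-2)\beta$ we
get $\beta\equiv 1\pmod{27}$ locally at $3$. By Hensel's lemma $\beta$ is then a
cube in $K_t\otimes\Q_3$, so $M(\delta)/M$ is unramified above $3$ as well.

The roots of $Y^3-3Y-t$ are $\zeta\delta+(\zeta\delta)^{-1}$ with $\zeta^3=1$.
None is rational, since $\zeta\delta$ has degree $3$ over $K_t$. The discriminant
$27(4-t^2)$ is $p$ times a nonzero rational square. Hence the splitting field
$N\subset M(\delta)$ is a totally real $S_3$-extension of $\Q$ containing
$\Q(\sqrt p)$. Every ramification index in $M(\delta)/\Q(\sqrt p)$ divides $2$, so
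the cyclic cubic extension $N/\Q(\sqrt p)$ is unramified. Both assertions follow.
\end{proof}

\begin{lem}\label{lem:genus}
If $j$ primes ramify in an imaginary quadratic field $K$, then
$2^{j-1}\mid h(K)$. If $p\equiv 3\pmod 4$ is prime, then $h(\Q(\sqrt{-p}))$ is
odd. If $p\equiv 5\pmod{12}$ is prime, then $h(\Q(\sqrt{-3p}))\equiv 2\pmod 4$.
\end{lem}

\begin{proof}
By genus theory the class group has $2$-rank $j-1$, which gives the first two
statements. In the third case the $2$-class group is cyclic. The class of the
prime above $3$ has order dividing $2$, and it is not a square because the genus
character takes the value $\bigl(\frac 3p\bigr)=-1$ on it. So the $2$-class group
has order $2$.
\end{proof}

\section{Trace Formula}\label{sec:trace}

In view of \S\ref{sec:class}, we need values of $t$ whose denominator is an
$m$-th power, which satisfy some congruences, and for which $h(K_t)$ is divisible
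by only a small power of $2$. The next theorem says that the condition on the
denominator can be added to the other two.

\begin{thm}\label{thm:approx}
Let $m\ge 3$ be odd, and let $S$ be a finite set of primes containing $2$ and $3$.
Let $t_0\in\Q\cap(-2,2)$, and suppose that some prime outside $S$ ramifies in
$K_{t_0}$. For each $s\in S$ let $U_s$ be a neighborhood of $t_0$ in $\Q_s$. Then
there is a $t\in\Q\cap(-2,2)$ such that
\begin{itemize}
\item[(a)] $t\in U_s$ and $K_t\otimes\Q_s\simeq K_{t_0}\otimes\Q_s$ for all $s\in S$;
\item[(b)] for every prime $v\notin S$, either $t\in\Z_v$ or $\ord_v t=-m$;
\item[(c)] some prime outside $S$ ramifies in $K_t$;
\item[(d)] $\ord_2 h(K_t)\le\ord_2 h(K_{t_0})$.
\end{itemize}
\end{thm}

We first deduce the results of the introduction from this.

\begin{proof}[Proof of Theorems \ref{thm:imag} and \ref{thm:cubic}]
We may assume $m\ge 3$. Fix a prime $s_0\equiv 1\pmod m$ at which no splitting
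behavior is prescribed, and a primitive root $g$ modulo $s_0$. Let $X$ be larger
than $s_0$ and all the prescribed primes, and let $S$ be the set of primes up to
$X$.

Suppose that $K_0$ is an imaginary quadratic field, ramified at some prime outside
$S$, in which $s_0$ splits as $\mathfrak s\bar{\mathfrak s}$. Choose
$\gamma\in\oo_{K_0}$ congruent to $g$ modulo $\mathfrak s$, to $1$ modulo
$\bar{\mathfrak s}$, and to $1$ modulo $s^3$ for every other $s\in S$. Put
$\beta_0=\gamma/\bar\gamma$ and $t_0=\beta_0+\beta_0^{-1}$. Since
$\beta_0\equiv g\pmod{\mathfrak s}$ we have $\beta_0\ne\pm1$, so $|t_0|<2$ and
$K_{t_0}=K_0$. Also $t_0-2=(\beta_0-1)^2/\beta_0\in 3^6\Z_3$. We may therefore
apply Theorem \ref{thm:approx} with
$$
U_3=2+3^6\Z_3,\qquad U_{s_0}=g+g^{-1}+s_0\Z_{s_0},\qquad
U_s=\Z_s\ \text{ for the other } s\in S.
$$
By (a), (b) and (c), the resulting $t$ satisfies the hypotheses of Lemma
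\ref{lem:order}.

For Theorem \ref{thm:imag}, use Dirichlet's theorem to pick a prime $p_0>X$ with
$p_0\equiv 3\pmod 4$ such that $K_0=\Q(\sqrt{-p_0})$ has the prescribed splitting
behavior and $s_0$ splits in it. Then $h(K_0)$ is odd, so $h(K_t)$ is odd by (d).
By Lemma \ref{lem:genus} and (c), $K_t$ has discriminant $-p$ for a prime $p>X$.
It has the prescribed splitting behavior by (a), and an ideal class of order $m$
by Lemma \ref{lem:order}. As $X$ is arbitrary, Theorem \ref{thm:imag} follows.

The class group of such a field has a cyclic quotient of order $m$, on which
complex conjugation acts by inversion. The corresponding unramified extension of
$\Q(\sqrt{-p})$ is dihedral of degree $2m$ over $\Q$. For $m=3$ its cubic
subfields have discriminant $-p$, by Hasse's formula. This is the complex case of
Theorem \ref{thm:cubic}.

For the totally real case take $m=3$, $s_0=7$ and $K_0=\Q(\sqrt{-3p_0})$, where
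$p_0>X$ is a prime congruent to $29$ modulo $84$. Then $7$ splits in $K_0$ and
$h(K_0)\equiv 2\pmod 4$. By (d) and Lemma \ref{lem:genus}, at most two primes
ramify in $K_t$. By (a) and (c), they are $3$ and a prime $p>X$. So $K_t$ has
discriminant $-3p$, which forces $p\equiv 1\pmod 4$, and Lemma \ref{lem:reflect}
applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:apps}]
Part (iii) was obtained in the last proof. If an extension of number fields is
totally ramified at some prime, then the class number of the smaller field divides
that of the larger \cite[Thm.~10.1]{washington}. Apply this to
$\Q(\sqrt p)\subset\Q(\zeta_p+\zeta_p^{-1})$ for $p\equiv1\pmod 4$, and to
$\Q(\sqrt{-p})\subset\Q(\zeta_p)$ for $p\equiv 3\pmod 4$, to get (i) and (ii).
\end{proof}

The rest of the paper is the proof of Theorem \ref{thm:approx}. We compute local
orbital integrals in \S\ref{sec:prelim}, and prove a lemma on traces of $m$-th
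powers in \S\ref{sec:input}. In \S\ref{sec:geom} we choose a quaternion algebra
and a test function and evaluate the geometric side of the trace formula. The
spectral side is treated in \S\ref{sec:spec}, and the two are compared in
\S\ref{sec:proof}.

\subsection{Preliminaries}\label{sec:prelim}

For an invertible element $\gamma$ of a quaternion algebra over a field of
characteristic zero, with reduced trace $\tr\gamma$ and reduced norm $N\gamma$, put
$$
t(\gamma)\ =\ \frac{(\tr\gamma)^2}{N\gamma}-2.
$$
This is unchanged by conjugation and by scaling. Suppose $t=t(\gamma)\ne\pm2$.
Then $\gamma$ has a unique scalar multiple with characteristic polynomial
$X^2-(t+2)X+(t+2)$, which is the polynomial of $1+\beta_t$. So $t$ determines the
conjugacy class of $\gamma$ modulo scalars. Since $\tr\gamma\ne0$, the centralizer
of $\gamma$ modulo scalars is the torus given by the quadratic algebra that
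$\gamma$ generates.

Let $v$ be a prime, and give $\PGL_2(\Z_v)$ measure one. For a quadratic \'etale
$\Q_v$-algebra $E$ with maximal order $\oo_E$, we normalize the measure on
$E^\times/\Q_v^\times$ so that $\oo_E^\times/\Z_v^\times$ has measure one. For
$f\in C_c^\infty(\PGL_2(\Q_v))$ and $t\in\Q_v\setminus\{\pm2\}$, choose $\gamma$
with $t(\gamma)=t$, let $E=\Q_v[\gamma]$, and set
$$
J_v(t,f)\ =\ \int_{(E^\times/\Q_v^\times)\backslash\PGL_2(\Q_v)}
f(g^{-1}\gamma g)\,dg.
$$

Let $T_{v^j}$ be the characteristic function of the image in $\PGL_2(\Q_v)$ of the
integral matrices whose determinant has valuation $j$. Under convolution $T_1$ is
the identity of the spherical Hecke algebra, and
$T_vT_{v^j}=T_{v^{j+1}}+vT_{v^{j-1}}$ for $j\ge1$. Define
$$
P_v\ =\ T_{v^m}-vT_{v^{m-2}}.
$$
If $T_v$ has eigenvalue $\alpha+\alpha'$ with $\alpha\alpha'=v$, then $T_{v^j}$ has
eigenvalue $\sum_{i=0}^j\alpha^i\alpha'^{\,j-i}$. Hence $P_v$ has eigenvalue
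$\alpha^m+\alpha'^{\,m}$.

\begin{lem}\label{lem:orbital}
Let $t\in\Q\cap(-2,2)$.
\begin{itemize}
\item[(i)] $J_v(t,T_{v^j})$ is an integer, and it vanishes unless $\ord_v t\ge -j$.
\item[(ii)] If $J_v(t,P_v)\ne0$, then $t\in\Z_v$ or $\ord_v t=-m$.
\item[(iii)] For all but finitely many $v$ we have $J_v(t,T_1)=1$. For every odd
$v$ there is a $j\ge0$ such that $J_v(t,T_{v^j})$ is odd.
\end{itemize}
\end{lem}

\begin{proof}
Put $E=K_t\otimes\Q_v$. The integral $J_v(t,T_{v^j})$ vanishes unless $1+\beta_t$
has a $\Q_v^\times$-multiple $\gamma\in\oo_E$ with $\ord_v N\gamma=j$. Suppose it
does. The integral is then a sum over the $E^\times$-orbits of lattices
$L\subset E$ with $\gamma L\subset L$. An orbit with multiplier ring $R$
contributes $[\oo_E^\times:R^\times]$, and every order $R$ belongs to exactly one
orbit. Let $\kappa=1,-1,0$ according as $v$ is split, inert or ramified. The order
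of conductor $v^i$ has unit index $v^{i-1}(v-\kappa)$ for $i\ge1$. So if
$\Z_v[\gamma]$ has conductor $v^k$, then
\begin{equation}\label{eq:orbital}
J_v(t,T_{v^j})\ =\ 1+(v-\kappa)\sum_{i=0}^{k-1}v^i.
\end{equation}
Since $t+2=(\tr\gamma)^2/N\gamma$, this proves (i).

Suppose $\ord_v t=-a<0$. Then $E=\Q_v\times\Q_v$, and the valuations of the two
components of $\gamma$ differ by $a$. Thus $\gamma$ exists exactly when $j-a$ is
even and nonnegative. In that case $k=(j-a)/2$, and \eqref{eq:orbital} equals
$v^{(j-a)/2}$. Therefore $J_v(t,T_{v^m})=vJ_v(t,T_{v^{m-2}})$ unless $a=m$, which
is (ii).

For all but finitely many $v$ we can take $\gamma=1+\beta_t$ and $j=k=0$. For any
odd $v$, start with an integral multiple $\gamma$ of $1+\beta_t$. If $\kappa=\pm1$,
then \eqref{eq:orbital} is odd. If $\kappa=0$, it is congruent to $k+1$ modulo $2$,
and replacing $\gamma$ by $v\gamma$ changes $(j,k)$ to $(j+2,k+1)$. This proves
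(iii).
\end{proof}

\begin{lem}\label{lem:test}
Let $s$ be a prime and $t_0\in\Q_s\setminus\{\pm2\}$. For every sufficiently small
compact open neighborhood $U$ of $t_0$ there is an
$f\in C_c^\infty(\PGL_2(\Q_s))$ which vanishes at $g$ unless $t(g)\in U$, and which
satisfies $J_s(t,f)=1$ for all $t\in U$.
\end{lem}

\begin{proof}
Let $f'$ be the characteristic function of a compact open set containing an element
$\gamma_0$ with $t(\gamma_0)=t_0$. For $t$ near $t_0$, the class with invariant $t$
meets the torus through $\gamma_0$ in a point near $\gamma_0$. Orbital integrals
are locally constant at such points. So $J_s(t,f')$ equals a constant $c>0$ on any
small enough $U$, and we take $f(g)=c^{-1}f'(g)\,1_U(t(g))$.
\end{proof}

\subsection{Algebraic Input}\label{sec:input}

Let $\oo$ be the ring of integers of a finite extension of $\Q_2$, with residue
field $\F$. A bar denotes reduction to $\F$. Let $D_m(X,Y)\in\Z[X,Y]$ be the
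polynomial such that $\tr(g^m)=D_m(\tr g,\det g)$ for $2\times2$ matrices $g$. It
is monic of degree $m$ in $X$.

We recall some properties of $\SL_2(\F_N)$ for $N=2^a\ge4$. This group is simple of
order $N(N^2-1)$ and has an element of order $N+1$. Each element of $\F_N$ is the
trace of at least one and at most $N(N+1)$ of its elements. Each of its
automorphisms is the product of an inner automorphism and a field automorphism
\cite{steinberg}.

\begin{lem}\label{lem:powers}
Let $m$ be odd and let $\Gamma$ be a group. Let
$\rho_1,\dots,\rho_k:\Gamma\to\GL_2(\oo)$ be homomorphisms with a common determinant
$\chi:\Gamma\to\Z_2^\times$. Suppose that each $\bar\rho_i(\Gamma)$ is conjugate over
$\overline{\F}_2$ to $\SL_2(\F_{N_i})$ with $N_i>4m^2$. Put
$$
\tau(\sigma)\ =\ (\tr\rho_1(\sigma),\dots,\tr\rho_k(\sigma))\ \in\ \oo^k,
$$
and let $A$ be the $\oo$-subalgebra of $\oo^k$ generated by $1$ and the elements
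$\tau(\sigma^m)$, $\sigma\in\Gamma$. Then $\tau(\sigma)\in A$ for every
$\sigma\in\Gamma$.
\end{lem}

\begin{proof}
We first show that if $\tr\bar\rho_i(\sigma^m)=\tr\bar\rho_j(\sigma^m)$ for all
$\sigma$, then $\tr\bar\rho_i=\tr\bar\rho_j$. For $\sigma\in\ker\bar\rho_i$, the
matrix $\bar\rho_j(\sigma)^m$ has trace $0$ and determinant $1$, so its square is
the identity. Thus $\bar\rho_j(\ker\bar\rho_i)$ is a normal subgroup of
$\SL_2(\F_{N_j})$ of exponent dividing $2m$. It is proper because $N_j+1>2m$, and so
it is trivial. By symmetry the two kernels coincide, and $N_i=N_j=N$, say. The two
maps onto $\SL_2(\F_N)$ differ by an automorphism, so
$\tr\bar\rho_j=\varphi\circ\tr\bar\rho_i$ for some $\varphi\in\Gal(\F_N/\F_2)$. By
assumption $\varphi$ fixes $D_m(x,1)$ for every $x\in\F_N$. There are at least
$N/m>\sqrt N$ such values, while a proper subfield has at most $\sqrt N$ elements.
Hence $\varphi=1$, as claimed.

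The ring $A$ is finite over $\oo$, so it is a product of complete local rings. As
$\oo^k$ is integral over $A$, every maximal ideal of $A$ is the kernel of one of the
$k$ coordinate maps $A\to\oo\to\F$. These are maps of $\oo$-algebras, so two of them
with the same kernel are equal. Grouping the coordinates by kernel, we see that $A$
is the product of its projections to the groups. By the previous paragraph,
$\tr\bar\rho_i$ is the same function for all $i$ in one group. We may treat each
group separately. So assume that $A$ is local with residue field $\F$, and that
$\tr\bar\rho_i=x$ for one function $x:\Gamma\to\F$ and all $i$.

Call $\sigma$ \emph{good} if $x(\sigma)$ is not a root of $X\,D_m'(X,1)$, where the
prime denotes differentiation in $X$. For such $\sigma$, the polynomial
$$
D_m(X,\chi(\sigma))-\tau(\sigma^m)\ \in\ A[X]
$$
has $x(\sigma)$ as a simple root modulo the maximal ideal. By Hensel's lemma this
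lifts to a root in $A$. The lift is unique in each coordinate, so the root is
$\tau(\sigma)$. Hence $\tau(\sigma)\in A$, and it is a unit because $x(\sigma)\ne0$.

Since $m$ is odd, $X\,D_m'(X,1)$ has degree $m$ over $\F_2$. The proportion of
elements of $\bar\rho_1(\Gamma)$ whose trace is one of its roots is therefore at most
$m/(N_1-1)<1/3$. So for any $\sigma\in\Gamma$ we can find $\eta\in\Gamma$ such that
$\eta$, $\sigma\eta$ and $\sigma\eta^{-1}$ are all good. The Cayley--Hamilton theorem
gives
$$
\tau(\sigma)\tau(\eta)\ =\ \tau(\sigma\eta)+\chi(\eta)\,\tau(\sigma\eta^{-1}),
$$
and we conclude that $\tau(\sigma)\in A$.
\end{proof}

\subsection{Contribution from the Conjugacy Classes}\label{sec:geom}

Let $m$, $S$, $t_0$ and the $U_s$ be as in Theorem \ref{thm:approx}, and write
$K_0=K_{t_0}$. We make four choices, in the following order.

\emph{The integer $n_0$.} By Lemma \ref{lem:orbital}(iii) there is a positive integer
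$n_0$, divisible by no prime of $S$, such that
\begin{equation}\label{eq:n0}
J_v\bigl(t_0,T_{v^{\ord_v n_0}}\bigr)\ \text{ is odd for every prime } v\notin S.
\end{equation}

\emph{The neighborhoods.} Shrink each $U_s$ so that it is compact open, avoids
$\pm2$, and has $t^2-4\in(t_0^2-4)\Q_s^{\times2}$ for all $t\in U_s$. Then the second
half of (a) follows from the first. The rational numbers $t\in(-2,2)$ satisfying
\begin{equation}\label{eq:isolate}
t\in U_s\ \text{ for all } s\in S,\qquad n_0t\in\Z_v\ \text{ for all } v\notin S
\end{equation}
have bounded denominators, so there are finitely many. Shrinking further, we may
assume that no $t\ne t_0$ is among them, and that Lemma \ref{lem:test} gives a
function $f_s$ for each $U_s$.

\emph{The primes $r$ and $q$.} Choose a prime $r>4m^2+1$ which is not in $S$ and is
unramified in $K_0$. Then choose a prime $q$ such that
\begin{equation}\label{eq:q}
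q\equiv 1\ \Bigl(\bmod\ 4\prod_{s\in S}s\Bigr),\qquad q\equiv-1\ (\bmod\ r),\qquad
q\text{ is inert in }K_0.
\end{equation}
These conditions are compatible, since the discriminant of $K_0$ has an odd prime
factor outside $S\cup\{r\}$. By Dirichlet's theorem we can take $q$ so large that
$n_0$ and $t_0\pm2$ are $q$-adic units. The first congruence has the consequence that
\begin{equation}\label{eq:split}
q\text{ splits in every quadratic field unramified at all primes outside }S.
\end{equation}

\emph{The function at $q$.} Let $B$ be the quaternion algebra over $\Q$ ramified at
$q$ and $\infty$, and let $G$ be its multiplicative group modulo scalars. For $v\ne q$
we identify $G(\Q_v)$ with $\PGL_2(\Q_v)$, using a maximal order of $B$. Let
$G_q^0\subset G(\Q_q)$ be the image of the units of the maximal order of
$B\otimes\Q_q$, and let $G_q^1$ be the image of the units congruent to $1$ modulo the
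maximal ideal. We give $G_q^0$ measure one. The quotient
$$
C\ =\ G_q^0/G_q^1\ =\ \F_{q^2}^\times/\F_q^\times
$$
is cyclic of order $q+1$. A uniformizer acts on it by inversion, and
$\Delta=G(\Q_q)/G_q^1$ is dihedral of order $2(q+1)$.

Embed $K_0$ in $B$, and let $c_0\in C$ be the image of the $q$-adic unit
$1+\beta_{t_0}$. Since $t_0\not\equiv\pm2\pmod q$, we have $c_0^2\ne1$. Choose
$z\in C$ of order $r$ with $z\ne c_0^{-1},c_0^{-2}$. Let $\phi$ be the function on
$\Delta$ with
$$
\phi(c_0)=1,\qquad \phi(c_0z)=-1,\qquad \phi=0\ \text{ elsewhere},
$$
and let $f_q$ be its pullback to $G(\Q_q)$. Define the orbital integral $J_q(t,f_q)$
as before. An element in the support of $f_q$ comes from a unit whose reduction is
not in $\F_q$. So $J_q(t,f_q)$ vanishes unless $q$ is inert in $K_t$. When $q$ is
inert the torus has measure one, and
$$
J_q(t,f_q)\ =\ \phi(c)+\phi(c^{-1})\ \in\ \Z,
$$
where $c\in C$ is the image of an element with invariant $t$. By the choice of $z$,
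\begin{equation}\label{eq:Jq}
J_q(t_0,f_q)\ =\ 1.
\end{equation}

Now put $S'=S\cup\{q\}$, and let $\hecke=\Z[T_v:v\notin S']$ be the spherical Hecke
algebra away from $S'$. For $n$ and $w$ prime to $S'$, with $w$ squarefree, write
$$
T_n=\prod_{v\mid n}T_{v^{\ord_v n}},\qquad P_w=\prod_{v\mid w}P_v.
$$
For $T\in\hecke$, let $\Lambda(T)$ be the trace of the function
$f=\bigl(\bigotimes_{s\in S}f_s\bigr)\otimes f_q\otimes T$ acting on the locally
constant functions on $G(\Q)\backslash G(\A_f)$. Here $\A_f$ is the ring of finite
ad\`eles.

\begin{lem}\label{lem:geom}
Let $T=\bigotimes_{v\notin S'}T^{(v)}\in\hecke$ be a product of local operators. Then
\begin{equation}\label{eq:geom}
\Lambda(T)\ =\ \sum_t h(K_t)\,J_q(t,f_q)\prod_{v\notin S'}J_v(t,T^{(v)}),
\end{equation}
where $t$ runs over the rational numbers in $(-2,2)$ which lie in $U_s$ for all
$s\in S$ and for which $q$ is inert in $K_t$. Only finitely many terms are nonzero.
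In particular $\Lambda(T)\in\Z$, and $\Lambda(T_{n_0})$ is an odd multiple of $h(K_0)$.
\end{lem}

\begin{proof}
As $G(\R)$ is compact, $G(\Q)$ is discrete and cocompact in $G(\A_f)$. The trace
formula for a compact quotient (see \cite[\S\S9--10]{gelbart}) reads
$$
\Lambda(T)\ =\ \sum_{\gamma}\vol\bigl(G_\gamma(\Q)\backslash G_\gamma(\A_f)\bigr)
\int_{G_\gamma(\A_f)\backslash G(\A_f)}f(g^{-1}\gamma g)\,dg,
$$
where $\gamma$ runs over the conjugacy classes of $G(\Q)$ and $G_\gamma$ is the
centralizer. The functions $f_s$ remove every class for which $t(\gamma)$ is not in
all the $U_s$, including those with $t(\gamma)=\pm2$. The classes with
$t(\gamma)\ne\pm2$ correspond bijectively to the $t\in\Q\cap(-2,2)$ such that $K_t$
embeds in $B$, that is, such that $q$ does not split in $K_t$. The function $f_q$
leaves only those for which $q$ is inert.

For such a class, $G_\gamma$ is the torus $K_t^\times/\Q^\times$. With our measures
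its covolume is $h(K_t)/[\oo_{K_t}^\times:\{\pm1\}]$. This equals $h(K_t)$, because
\eqref{eq:split} excludes $\Q(i)$ and $\Q(\sqrt{-3})$. The integral is the product of
the local integrals, and those at $s\in S$ equal $1$. This proves \eqref{eq:geom}.
Since $q$ is inert in $K_t$ we have $t\in\Z_q$. So by Lemma \ref{lem:orbital}(i) the
nonzero terms have $t$ of bounded denominator, and they are integers.

When $T=T_{n_0}$, every nonzero term satisfies \eqref{eq:isolate}, so only $t_0$ can
contribute. Its term is an odd multiple of $h(K_0)$ by \eqref{eq:n0} and
\eqref{eq:Jq}.
\end{proof}

\subsection{Contribution from the Newforms}\label{sec:spec}

The space of locally constant functions on $G(\Q)\backslash G(\A_f)$ is admissible,
and is a direct sum of irreducible representations $\pi=\bigotimes_v\pi_v$. Let
$\pi_1,\dots,\pi_k$ be the finitely many summands which are unramified outside $S'$
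and for which the number
$$
b_\pi\ =\ \prod_{v\in S'}\tr\pi_v(f_v)
$$
is nonzero. Write $b_i=b_{\pi_i}$, and let $\lambda_i:\hecke\to\C$ be the system of
eigenvalues of $\pi_i$. Then
\begin{equation}\label{eq:spec}
\Lambda(T)\ =\ \sum_{i=1}^k b_i\,\lambda_i(T)\qquad(T\in\hecke).
\end{equation}

Let $\pi$ be one of the $\pi_i$. Since $\pi_q(f_q)\ne0$, the representation $\pi_q$
has a nonzero vector fixed by the normal subgroup $G_q^1$, so it factors through
$\Delta$. The trace of $\pi_q(f_q)$ is a multiple of
$\tr\pi_q(c_0)-\tr\pi_q(c_0z)$, so $\pi_q(z)\ne1$. The one-dimensional
representations of $\Delta$ are trivial on $z$, which has odd order. Hence
$\pi_q=\Ind_C^\Delta\theta$ for a character $\theta$ of $C$ whose order is divisible
by $r$. In particular $\pi$ is not one-dimensional.

By the Jacquet--Langlands correspondence \cite[\S16]{jl}, each $\pi_i$ therefore
corresponds to a newform of weight two and trivial character, with level supported on
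$S'$ and with Hecke eigenvalues $\lambda_i(T_v)$ for $v\notin S'$. Fix an isomorphism
$\C\simeq\overline{\Q}_2$. For a large enough ring $\oo$ as in \S\ref{sec:input}, the
newforms have continuous Galois representations
$$
\rho_i:\Gal(\overline{\Q}/\Q)\longrightarrow\GL_2(\oo)
$$
with the following properties.
\begin{itemize}
\item[(1)] The representation $\rho_i$ is unramified outside $S'$, its determinant is
the $2$-adic cyclotomic character, and $\tr\rho_i(\Frob_v)=\lambda_i(T_v)$ for
$v\notin S'$.
\item[(2)] Over $\overline{\Q}_2$, the restriction of $\rho_i$ to an inertia group
$I_q$ at $q$ is $(\theta\circ\omega)\oplus(\theta\circ\omega)^{-1}$. Here $\theta$ is
the character attached to $\pi_i$ above, and $\omega:I_q\to\F_{q^2}^\times\to C$ is
the surjection given by a fundamental character of level two.
\end{itemize}
Property (1) is the theorem of Eichler and Shimura. Property (2) is Carayol's
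local-global compatibility theorem \cite{carayol}, combined with the explicit local
Langlands and Jacquet--Langlands correspondences in level zero
\cite[\S\S34, 56]{bh}.

The next argument is that of Khare and Wintenberger \cite{kw}.

\begin{lem}\label{lem:image}
For each $i$, the image of $\bar\rho_i$ is conjugate over $\overline{\F}_2$ to
$\SL_2(\F_N)$ for some $N>4m^2$.
\end{lem}

\begin{proof}
The cyclotomic character is trivial modulo $2$, so $\bar\rho=\bar\rho_i$ takes values
in $\SL_2(\overline{\F}_2)$. By (2), the group $\bar\rho(I_q)$ is cyclic, generated by
an element with eigenvalues $\zeta^{\pm1}$, where the order of $\zeta$ is odd, divides
$q+1$, and is divisible by $r$. These eigenvalues are distinct, so $\bar\rho(I_q)$ is
diagonalizable and has odd order. Conjugation by a Frobenius element at $q$ raises the
generator to the $q$-th power, which inverts it. So Frobenius interchanges the two
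eigenlines, and $\bar\rho$ is absolutely irreducible on the decomposition group at $q$.

By Dickson's theorem \cite[II.8.27]{huppert}, a finite irreducible subgroup of
$\SL_2(\overline{\F}_2)$ is dihedral of twice odd order, or is conjugate to
$\SL_2(\F_N)$ with $N=2^a\ge4$. Suppose the image is dihedral. Its cyclic subgroup of
index two defines a quadratic field unramified outside $S'$. This field is unramified
at $q$ too, because $\bar\rho(I_q)$ has odd order. By \eqref{eq:split}, $q$ splits in
it. Then the decomposition group at $q$ has cyclic image, a contradiction. So the image
is $\SL_2(\F_N)$. Its order is divisible by $r$, whence $N\ge r-1>4m^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}\label{sec:proof}

Let $e=\ord_2h(K_0)$. We claim that
\begin{equation}\label{eq:claim}
2^{e+1}\nmid\Lambda(P_w)\quad\text{for some squarefree $w$ prime to $S'$.}
\end{equation}
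Put $\lambda=(\lambda_1,\dots,\lambda_k):\hecke\to\oo^k$, and define a continuous
$\oo$-linear map $L:\oo^k\to\overline{\Q}_2$ by $L(y)=\sum_ib_iy_i$. By
\eqref{eq:spec} we have $\Lambda=L\circ\lambda$. Let $\tau$ and $A$ be as in Lemma
\ref{lem:powers}, for the representations $\rho_i$ of \S\ref{sec:spec}. Property (1)
and the formula for the eigenvalues of $P_v$ give
$$
\lambda(T_v)=\tau(\Frob_v),\qquad \lambda(P_v)=\tau(\Frob_v^m)\qquad(v\notin S').
$$

Suppose that \eqref{eq:claim} fails. As an $\oo$-module, $A$ is spanned by the products
$\tau(\sigma_1^m)\cdots\tau(\sigma_l^m)$ with $l\ge0$. By the Chebotarev density
theorem, each such product can be approximated arbitrarily well by
$\lambda(P_{v_1\cdots v_l})$, with $v_1,\dots,v_l$ distinct primes outside $S'$. Hence
$$
L(A)\ \subset\ 2^{e+1}\oo.
$$
On the other hand, Lemmas \ref{lem:image} and \ref{lem:powers} show that
$\lambda(T_v)\in A$ for all $v\notin S'$, and so $\lambda(T_{n_0})\in A$. It follows
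that $2^{e+1}$ divides the integer $\Lambda(T_{n_0})$. This contradicts Lemma
\ref{lem:geom}, and \eqref{eq:claim} is proved.

Take $w$ as in \eqref{eq:claim}, and apply \eqref{eq:geom} with $T=P_w$. Some term of
the sum is not divisible by $2^{e+1}$; let $t$ be its index. The orbital integrals in
this term are nonzero integers, so $2^{e+1}\nmid h(K_t)$. This is (d). Property (a)
holds for every index of the sum. Since $q$ is inert in $K_t$, property (c) follows
from \eqref{eq:split}, and we also have $t\in\Z_q$. At the remaining primes outside
$S$, property (b) follows from Lemma \ref{lem:orbital}(ii) if $v\mid w$, and from Lemma
\ref{lem:orbital}(i) with $j=0$ if $v\nmid w$. \qed

\begin{remark}
The argument produces a suitable prime beyond any given bound, but we have not
extracted a lower bound for the number of such primes up to $X$. One expects a positive
proportion of all primes in Theorems \ref{thm:imag} and \ref{thm:cubic}. For comparison,
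the cubic fields of \cite{taniguchi}, whose discriminants have at most three prime
factors, number $\gg X/\log X$ up to $X$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ankeny} N. C. Ankeny and S. Chowla, \emph{On the divisibility of the class
number of quadratic fields}, Pacific J. Math. \textbf{5} (1955), 321--324.

\bibitem{ach} N. C. Ankeny, S. Chowla and H. Hasse, \emph{On the class-number of the
maximal real subfield of a cyclotomic field}, J. Reine Angew. Math. \textbf{217}
(1965), 217--220.

\bibitem{belabas} K. Belabas and \'E. Fouvry, \emph{Sur le $3$-rang des corps
quadratiques de discriminant premier ou presque premier}, Duke Math. J. \textbf{98}
(1999), 217--268.

\bibitem{bh} C. J. Bushnell and G. Henniart, \emph{The local Langlands conjecture for
$\GL(2)$}, Grundlehren Math. Wiss. 335, Springer, 2006.

\bibitem{byeon} D. Byeon and S. Lee, \emph{Divisibility of class numbers of imaginary
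quadratic fields whose discriminant has only two prime factors}, Proc. Japan Acad.
Ser. A \textbf{84} (2008), 8--10.

\bibitem{carayol} H. Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees
aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986),
409--468.

\bibitem{gelbart} S. Gelbart, \emph{Automorphic forms on adele groups}, Ann. of Math.
Studies 83, Princeton Univ. Press, 1975.

\bibitem{hartung} P. Hartung, \emph{Proof of the existence of infinitely many imaginary
quadratic fields whose class number is not divisible by $3$}, J. Number Theory
\textbf{6} (1974), 276--278.

\bibitem{hasse} H. Hasse, \emph{Arithmetische Theorie der kubischen Zahlk\"orper auf
klassenk\"orpertheoretischer Grundlage}, Math. Z. \textbf{31} (1930), 565--582.

\bibitem{hoang} T. Ho\`ang, \emph{Relative class numbers of CM extensions: valuation
bounds and indivisibility}, arXiv:2611.36495.

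\bibitem{horie} K. Horie, \emph{Trace formulae and imaginary quadratic fields}, Math.
Ann. \textbf{288} (1990), 605--612.

\bibitem{huppert} B. Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem{jl} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$},
Lecture Notes in Math. 114, Springer, 1970.

\bibitem{kw} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)},
Invent. Math. \textbf{178} (2009), 485--504.

\bibitem{milovic} D. Milovic, \emph{The infinitude of $\Q(\sqrt{-p})$ with class number
divisible by $16$}, Acta Arith. \textbf{178} (2017), 201--233.

\bibitem{nagell} T. Nagell, \emph{\"Uber die Klassenzahl imagin\"ar-quadratischer
Zahlk\"orper}, Abh. Math. Sem. Univ. Hamburg \textbf{1} (1922), 140--150.

\bibitem{plans} B. Plans, \emph{On the minimal number of ramified primes in some
solvable extensions of $\Q$}, Pacific J. Math. \textbf{215} (2004), 381--391.

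\bibitem{scholz} A. Scholz, \emph{\"Uber die Beziehung der Klassenzahlen quadratischer
K\"orper zueinander}, J. Reine Angew. Math. \textbf{166} (1932), 201--203.

\bibitem{steinberg} R. Steinberg, \emph{Automorphisms of finite linear groups}, Canad.
J. Math. \textbf{12} (1960), 606--615.

\bibitem{taniguchi} T. Taniguchi and F. Thorne, \emph{Levels of distribution for sieve
problems in prehomogeneous vector spaces}, Math. Ann. \textbf{376} (2020), 1537--1559.

\bibitem{washington} L. C. Washington, \emph{Introduction to cyclotomic fields}, 2nd
ed., Grad. Texts in Math. 83, Springer, 1997.

\bibitem{wiles} A. Wiles, \emph{On class groups of imaginary quadratic fields}, J.
London Math. Soc. (2) \textbf{92} (2015), 411--426.

\end{thebibliography}

\end{document}
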